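\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\gon}{gon}

\title{Secant Planes of Codimension Two to Projective Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for $e\le 2r-2$, a linear series of dimension $r$ and degree $d$ on a smooth complex curve has an $e$-secant $(r-2)$-plane if and only if the gonality of the curve is at most $d-e$. This solves the existence problem for secant planes of codimension two whenever their expected dimension is nonnegative, with no generality assumption on the curve or on the series. For $r\ge3$ we also prove that the $(2r-2)$-secant planes counted by Castelnuovo exist in every degree $d\ge 4r-2$. This bound is sharp.
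\end{abstract}

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g$, and let $\ell=(L,V)$ be a $g^r_d$ on $C$. Thus $L$ is a line bundle of degree $d$, and $V\subset H^0(L)$ has dimension $r+1$. We say that $\ell$ has an \emph{$e$-secant $(r-2)$-plane} if two independent sections in $V$ vanish on an effective divisor of degree $e$. When $\ell$ embeds $C$ in $\PP^r$, this means that some linear space of codimension two meets $C$ in at least $e$ points, counted with multiplicity. Such divisors form a degeneracy locus of expected dimension $2r-2-e$ in the symmetric product of $C$. The existence problem for these planes asks when the locus is nonempty, given that $e\le 2r-2$.

The basic case is $e=2r-2$, where finitely many planes are expected. Their virtual number was found by Cayley for $r=3$, and by Castelnuovo \cite{Cas89} in general. In \cite{Mac62}, Macdonald computes the virtual classes of all secant loci. If the virtual number is nonzero, then the planes exist. But the number is an alternating sum, and the planes can fail to exist. For instance, a smooth plane curve has no double point, and a smooth intersection of two cubics in $\PP^3$ has no quadrisecant line.

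Existence has been established under various extra assumptions. When $g-d+r\le1$, it can be decided from Macdonald's formula (see \cite[Chapter VIII, \S4]{ACGH85}, with the correction in \cite[\S8]{Hui13}). In \cite{Far08}, Farkas proves that Castelnuovo's number is enumerative for a general series on a general curve, in a suitable numerical range. In \cite{CM91}, Coppens and Martens use positivity of Chern classes to treat arbitrary curves. For planes of codimension two, their result gives existence when $e\le 2r-3$ and $d\ge 2e-1$. In particular, there is a $(2r-3)$-secant $(r-2)$-plane when $d\ge 4r-7$, which is one point short of Castelnuovo's case. In \cite{ELMS89}, Eisenbud, Lange, Martens and Schreyer study curves whose Clifford index is not computed by a pencil. These carry series with no $(2r-2)$-secant $(r-2)$-plane, and they construct examples of degree $4r-3$ for every $r\ge 3$.

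There is one evident obstruction. Projection from an $e$-secant $(r-2)$-plane gives a pencil of degree at most $d-e$, so the gonality $\gon(C)$ must be at most $d-e$. We will show that there is no other obstruction.

\begin{theorem}\label{thm:main}
Let $\ell$ be any $g^r_d$ on a smooth connected complex projective curve $C$, and let $0\le e\le 2r-2$. Then $\ell$ has an $e$-secant $(r-2)$-plane if and only if $\gon(C)\le d-e$.
\end{theorem}

Equivalently, every $g^r_d$ contains a pencil whose moving part has degree at most $\max\{\gon(C),\,d-2r+2\}$. The series is allowed to be incomplete, to have base points, and to define a map that is not birational. One step in the proof is the following sharp bound.

\begin{theorem}\label{thm:degree}
If $r\ge3$ and $d\ge 4r-2$, then every $g^r_d$ on a smooth connected complex projective curve has a $(2r-2)$-secant $(r-2)$-plane.
\end{theorem}

By taking curve sections, we also obtain a statement in higher dimension.

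\begin{corollary}\label{cor:irr}
Let $X\subset\PP^{n+b}$ be a smooth nondegenerate variety of dimension $n\ge 1$, codimension $b\ge2$ and degree $d\ge 4b+2$. Then some linear projection $X\dashrightarrow\PP^n$ is dominant of degree at most $d-2b$.
\end{corollary}

The difficulty is that Castelnuovo's number changes sign as the genus grows. We will show that the absence of secant planes bounds the genus, and that the number is strictly positive up to this bound. The idea of comparing a genus bound with the zeros of Castelnuovo's number is used in \cite{ELMS89}, for series computing the Clifford dimension and $r\le9$. Our genus bound comes from the second differences of $h^0(L^{\otimes j})$. To estimate them, we modify a line bundle repeatedly without increasing the second difference, until the base point free pencil trick applies. This is similar in spirit to Hamidoune's isoperimetric method in additive combinatorics \cite{Ham96}. Planes of codimension greater than two are not treated here.

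Section~\ref{sec:prelim} contains a recurrence for Castelnuovo's numbers and a criterion for a divisor to impose independent conditions. In Section~\ref{sec:main} we prove the genus bound and the positivity statement, deduce the three results above, and give examples showing that the bounds on $e$ and $d$ are optimal.

\section{Preliminaries}\label{sec:prelim}

We write line bundles additively and denote the canonical bundle by $K$. For a subspace $V\subset H^0(L)$ and an effective divisor $E$, we let $V(-E)\subset V$ be the space of sections vanishing on $E$. The number of conditions that $E$ imposes on $V$ is
\[\rho_V(E)=\dim V-\dim V(-E).\]
To a $g^r_d$ on a curve of genus $g$ we attach the integers
\[c=d-2r,\qquad i=g-d+r,\qquad m=g-2c-3.\]
They satisfy $i=m+c-r+3$. By Riemann--Roch, $h^1(L)\ge i$, with equality for a complete series.

\begin{definition}
A $g^r_d$ with $r\ge1$ is \emph{sparse} if it has no $(2r-2)$-secant $(r-2)$-plane.
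\end{definition}

A pencil is never sparse. A $g^2_d$ is sparse exactly when it embeds $C$ as a smooth plane curve of degree $d$.

We use three classical facts from \cite{ACGH85}. A smooth plane curve of degree $d\ge2$ has gonality $d-1$. If a base point free $g^r_d$ with $r\ge 2$ is birational, then Castelnuovo's bound states that
\begin{equation}\label{eq:castbound}
g\le\sum_{j\ge1}\max\{0,\ d-1-j(r-1)\}.
\end{equation}
Finally, let $W\subset H^0(A)$ be a base point free pencil with basis $w_1,w_2$. The base point free pencil trick states that the kernel of $H^0(M)\otimes W\to H^0(M+A)$ consists of the tensors $tw_1\otimes w_2-tw_2\otimes w_1$ with $t\in H^0(M-A)$. Hence for any $V\subset H^0(M)$,
\begin{equation}\label{eq:trick}
\ker\bigl(V\otimes W\to H^0(M+A)\bigr)\simeq\{t\in H^0(M-A)\mid tW\subset V\}.
\end{equation}

\subsection{Castelnuovo's Numbers}

On the symmetric product $C_{2r-2}$ there is a vector bundle $L^{[2r-2]}$ whose fiber at $D$ is $H^0(L|_D)$. The $(2r-2)$-secant $(r-2)$-planes correspond to the locus where $V\otimes\OO\to L^{[2r-2]}$ has rank at most $r-1$. If this locus is empty, its Porteous class is zero. The degree of the class is a polynomial in $d$, given by the formula of Castelnuovo and Macdonald.

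\begin{theorem}[{\cite[Chapter VIII, \S4]{ACGH85}, \cite[\S1]{ELMS89}}]\label{thm:cast}
If a curve of genus $g$ carries a sparse $g^r_d$, then the number
\[N(d,g,r)=\sum_{j=0}^{r-1}\frac{(-1)^j}{r-j}\binom{d-r-j+1}{r-1-j}\binom{d-r-j}{r-1-j}\binom gj\]
is zero.
\end{theorem}

It is convenient to vary $r$ while keeping $g$ and $c$ fixed.

\begin{lemma}\label{lem:rec}
Fix $g\ge0$ and $c\ge-1$. Put $N_0=0$ and $N_p=N(c+2p,g,p)$ for $p\ge1$. Then
\begin{equation}\label{eq:gen}
\sum_{p\ge1}N_pz^{p-1}=(1-z)^m\,Q(z),\qquad Q(z)=\sum_{n\ge0}\frac1{n+1}\binom{c+1}n\binom cn z^n.
\end{equation}
Moreover, with $\Gamma=(c+1)(c+2)$ and $\sigma=g-c-1$, we have for all $p\ge1$
\begin{equation}\label{eq:rec}
p(p+1)N_{p+1}=\bigl(\Gamma-2p(\sigma-p)\bigr)N_p-(\sigma-p)(\sigma-p+1)N_{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F(z)$ be the left hand side of \eqref{eq:gen}. The substitution $n=p-1-j$ gives
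\[F(z)=(1-z)^g\sum_{n\ge0}\binom{c+2+n}n\binom{c+1+n}n\frac{z^n}{n+1}.\]
The sum is the hypergeometric series ${}_2F_1(c+3,c+2;2;z)$. By Euler's transformation it equals $(1-z)^{-2c-3}\,{}_2F_1(-c-1,-c;2;z)$, and the last factor is $Q(z)$. This proves \eqref{eq:gen}.

The hypergeometric equation for $Q$ is
\[z(1-z)Q''+(2+2cz)Q'-c(c+1)Q=0.\]
Substituting $Q=(1-z)^{-m}F$ and writing $s=m+c=\sigma-2$, we obtain
\[z(1-z)^2F''+2(1-z)(1+sz)F'+\bigl(s(s+1)z+2m-c(c+1)\bigr)F=0.\]
The coefficient of $z^{p-1}$ in this equation is \eqref{eq:rec}.
\end{proof}

\begin{corollary}\label{cor:m}
A sparse $g^r_d$ with $c\ge-1$ has $m\ge0$. If $c\ge 2r-2$, then $m\ge2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:cast}, $N_r=0$. The coefficients $q_n$ of $Q$ are nonnegative and $q_0=1$, so $m<0$ would give $N_r>0$. Now assume $c\ge2r-2$. If $m=0$, then $N_r=q_{r-1}>0$. If $m=1$, then $N_r=q_{r-1}-q_{r-2}$, which is positive because
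\[\frac{q_{r-1}}{q_{r-2}}=\frac{(c-r+3)(c-r+2)}{r(r-1)}>1.\qedhere\]
\end{proof}

The recurrence also gives a version of the theorem of Coppens and Martens \cite{CM91}, in which their assumption on the degree is replaced by one on the speciality.

\begin{lemma}\label{lem:CM}
Every $g^r_d$ with $r\ge2$ and $i\ge2$ has a $(2r-3)$-secant $(r-2)$-plane.
\end{lemma}

\begin{proof}
Suppose that $(L,V)$ has no such plane, and let $x\in C$ be a general point. Then $(L+x,V)$ is a sparse $g^r_{d+1}$, and $(L-x,V(-x))$ is a sparse $g^{r-1}_{d-1}$. Clifford's theorem gives $c\ge0$. We apply Lemma~\ref{lem:rec} with $c+1$ in place of $c$, so that $\sigma=i+r-2$ and $N_r=N_{r-1}=0$. Since $\sigma-p\ge i-1>0$ for $p\le r-1$, descending induction in \eqref{eq:rec} gives $N_1=0$. But $N_1=1$.
\end{proof}

\subsection{Independent Conditions}

The following standard duality argument applies to nonreduced divisors as well. When $U=V$, it is a form of the criterion for imposing independent conditions on quadrics that is used in \cite{ELMS89}.

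\begin{lemma}\label{lem:indep}
Let $V\subset H^0(L)$ and $U\subset H^0(M)$ be subspaces, and let $E$ be an effective divisor such that
\[\rho_V(E')+\rho_U(E')>\deg E'\qquad\text{for all }0<E'\le E.\]
Then $V\otimes U\to H^0((L+M)|_E)$ is surjective.
\end{lemma}

\begin{proof}
Otherwise, let $E'\le E$ be minimal among the subdivisors for which surjectivity fails. Let $\lambda$ be a nonzero linear form on $H^0((L+M)|_{E'})$ that vanishes on the image of $V\otimes U$. By minimality, $\ker\lambda$ contains no nonzero $\OO_{E'}$-submodule. Hence $(v,u)\mapsto\lambda(vu)$ is a perfect pairing between $H^0(L|_{E'})$ and $H^0(M|_{E'})$. The images of $V$ and $U$ are orthogonal, so $\rho_V(E')+\rho_U(E')\le\deg E'$. This is a contradiction.
\end{proof}

\section{Secant Planes}\label{sec:main}

Most of the work lies in Theorem~\ref{thm:degree}, which we prove by contradiction. Once it is known, Theorem~\ref{thm:main} only has to be checked in low degree, where one can argue directly with a pencil of minimal degree.

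\subsection{Setup}\label{sec:setup}

In Sections~\ref{sec:setup}--\ref{sec:pos} we assume that $\ell=(L,V)$ is a sparse $g^r_d$ with
\[r\ge3,\qquad c\ge2r-2,\]
and that $r$ is minimal among all such series. By Corollary~\ref{cor:m},
\begin{equation}\label{eq:mi}
m\ge2,\qquad i=m+c-r+3\ge r+3.
\end{equation}
Minimality implies that divisors of small degree impose many conditions on $V$.

\begin{lemma}\label{lem:position}
Every effective divisor $E$ with $0<\deg E\le2r-1$ satisfies
\[\deg E\le2\rho_V(E)-1.\]
In particular, $\ell$ is base point free.
\end{lemma}

\begin{proof}
If $x$ is a base point, then $(L-x,V)$ has a $(2r-3)$-secant $(r-2)$-plane by Lemma~\ref{lem:CM}. Adding $x$ to the secant divisor contradicts the sparseness of $\ell$. So $\ell$ is base point free.

Suppose now that $s=\rho_V(E)$ satisfies $2s\le\deg E\le 2r-1$. Then $1\le s\le r-1$. Choose $E'\le E$ of degree $2s$. The series $(L-E',V(-E))$ is a $g^{r-s}_{d-2s}$ with the same invariant $c$ as $\ell$. It is sparse, since $E'$ can be added to any of its secant divisors. Thus $r-s\ge2$, and minimality forces $r-s=2$.

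It follows that $C$ is a smooth plane curve of degree $c+4$, so $g=(c+2)(c+3)/2$. It also follows that $\ell$ is birational. Put $n=r-1\ge2$. By \eqref{eq:castbound},
\[g\le\max_{k}\Bigl(k(d-1)-\frac{nk(k+1)}2\Bigr)\le\frac{(d-1-n/2)^2}{2n}=\frac{(c+1+3n/2)^2}{2n}.\]
We have $c+1+3n/2\le\sqrt n\,(c+2)$ for all $c\ge2n$. Indeed, for $c=2n$ this follows from $7n/2+1\le4n\le2\sqrt n\,(n+1)$, and the right hand side grows faster in $c$. Hence $g\le(c+2)^2/2$, a contradiction.
\end{proof}

By Lemma~\ref{lem:CM}, we can fix an effective divisor $D$ of degree $2r-3$ and a two-dimensional subspace $W\subset V(-D)$. Since $\ell$ is sparse, $W$ is a base point free pencil in $H^0(L-D)$. By Lemmas~\ref{lem:indep} and~\ref{lem:position},
\begin{equation}\label{eq:quadrics}
V\otimes V\to H^0(2L|_D)\quad\text{is surjective.}
\end{equation}

\subsection{Degree and Genus}

For a line bundle $P$ on $C$, consider the second difference
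\[\Delta(P)=h^0(P+2L)-2h^0(P+L)+h^0(P).\]
By Riemann--Roch, replacing $h^0$ with $h^1$ does not change this number. The genus bound will follow from the next estimate.

\begin{proposition}\label{prop:delta}
Let $P$ be a globally generated line bundle.
\begin{enumerate}
\item[\textup{(i)}] If $h^1(P+2L)>0$, then $\Delta(P)\ge2r-3$.
\item[\textup{(ii)}] If $h^1(P+2L)=0$ and $h^1(P+L)\ge2$, then $\Delta(P)\ge2r-4$.
\end{enumerate}
\end{proposition}

The proof needs two lemmas. The first says that whenever the pencil $W$ does not give the estimate, we can enlarge $P$ without increasing $\Delta(P)$.

\begin{lemma}\label{lem:modify}
Let $P$ be globally generated. Then either $\Delta(P)\ge2r-3$, or there is a globally generated line bundle $P'$ with $\deg P'>\deg P$ such that $\Delta(P')\le\Delta(P)$ and
\[h^1(P'+2L)=h^1(P+2L),\qquad h^1(P'+L)\ge h^1(P+L)-(r-2).\]
\end{lemma}

\begin{proof}
Assume first that $h^0(P+D)=h^0(P)$. Some section of $P$ vanishes at no point of $D$, so \eqref{eq:quadrics} gives
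\[h^0(P+2L)=h^0(P+2L-D)+2r-3.\]
The pencil trick for $W$ and $P+L$ gives
\[h^0(P+2L-D)\ge2h^0(P+L)-h^0(P+D).\]
Together these show that $\Delta(P)\ge2r-3$.

Otherwise, let $E\le D$ be minimal with $h^0(P+E)>h^0(P)$, and put $P'=P+E$. By minimality, $h^0(P')=h^0(P)+1$, and a section $\tau\in H^0(P')\setminus H^0(P)$ vanishes at no point of $E$. In particular, $P'$ is globally generated. Write $\varepsilon=\deg E$ and $\rho=\rho_V(E)$. Restricting $\tau V$ and $\tau V\cdot V$ to $E$ and using \eqref{eq:quadrics}, we find
\[h^0(P'+L)\ge h^0(P+L)+\rho,\qquad h^0(P'+2L)=h^0(P+2L)+\varepsilon.\]
Hence $\Delta(P')-\Delta(P)\le\varepsilon-2\rho+1$, which is at most $0$ by Lemma~\ref{lem:position}. The statements about $h^1$ follow from Riemann--Roch, because $\varepsilon-\rho\le(\varepsilon-1)/2\le r-2$.
\end{proof}

The second lemma handles the case where $h^1(P+L)$ is too small for another modification.

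\begin{lemma}\label{lem:tail}
Let $B$ be a line bundle with $2\le h^0(B)\le r-1$ and $h^1(B)\ge2$. Then
\[h^0(B+L)-2h^0(B)\ge2r-4.\]
\end{lemma}

\begin{proof}
We use induction on $\deg B$. Put $U=H^0(B)$ and $y=\dim U$. Call a nonzero effective divisor $E$ \emph{heavy} if $\rho_U(E)\le y-2$ and $\deg E\ge2\rho_U(E)$.

Suppose that a heavy divisor exists, and let $E$ be a minimal one. We claim that
\begin{equation}\label{eq:heavy}
h^0(B+L)\ge h^0(B+L-E)+2\rho_U(E).
\end{equation}
This is clear if $\rho_U(E)=0$. Otherwise, minimality gives $\deg E=2\rho_U(E)\le2r-6$, and $\deg E'\le2\rho_U(E')$ for all $E'\le E$. By Lemmas~\ref{lem:position} and~\ref{lem:indep}, $E$ imposes independent conditions on $H^0(B+L)$, which proves \eqref{eq:heavy}. The bundle $B-E$ has $y-\rho_U(E)\ge2$ sections and satisfies the hypotheses of the lemma. So the result follows from \eqref{eq:heavy} by induction.

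Suppose next that there is no heavy divisor. If $y=2$, put $G=0$. If $y\ge3$, Lemma~\ref{lem:CM} applied to $(B,U)$ gives an effective divisor $G$ of degree $2y-5$ with $h^0(B-G)\ge2$. In both cases, put $A=B-G$ and choose a two-dimensional subspace $W'\subset H^0(A)$. This pencil is base point free, since a base point $x$ would make $G+x$ heavy. No subdivisor of $G$ is heavy, so Lemmas~\ref{lem:position} and~\ref{lem:indep} give
\[h^0(B+L)=h^0(A+L)+\deg G\ge h^0(A+L)+2y-5.\]
It remains to show that $h^0(A+L)\ge2r+1$. By \eqref{eq:trick}, it is enough to prove that
\[Z=\{t\in H^0(L-A)\mid tW'\subset V\}\]
has dimension at most one. Assume that $\dim Z\ge2$, and take nonzero elements $t\in Z$ and $w\in W'$. The subspaces $tW'$ and $wZ$ of $V$ both have dimension at least two, and they vanish on the divisors of $t$ and $w$ respectively. Since $\ell$ is sparse, $d-\deg A\le2r-3$ and $\deg A\le2r-3$. This contradicts $d\ge4r-2$.
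\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:delta}]
Suppose that (i) or (ii) fails. In both cases $P$ is special, so its degree is bounded, and we may take a counterexample $P$ of maximal degree.

In case (i), Lemma~\ref{lem:modify} produces a counterexample of larger degree. The same happens in case (ii) if $h^1(P+L)\ge r$. So we are in case (ii) with $2\le h^1(P+L)\le r-1$. The bundle $B=K-P-L$ has $h^1(B)=h^0(P+L)\ge r+1$. Serre duality and Lemma~\ref{lem:tail} then give
\[\Delta(P)=h^1(P)-2h^1(P+L)=h^0(B+L)-2h^0(B)\ge2r-4,\]
a contradiction.
\end{proof}

\begin{corollary}\label{cor:genus}
There is an integer $a\ge2$ such that
\begin{equation}\label{eq:genus}
i-1\le a\Bigl(c+\frac32\Bigr)-\Bigl(r-\frac32\Bigr)a^2.
\end{equation}
\end{corollary}

\begin{proof}
Put $\delta_j=h^0(jL)-h^0((j-1)L)$. Then $\delta_1\ge r$, and $\delta_j-\delta_{j-1}=\Delta((j-2)L)$ for $j\ge2$. For every $n\ge1$, Riemann--Roch gives
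\[g=h^1(nL)+\sum_{j=1}^n(d-\delta_j).\]
Let $t\ge1$ be the largest integer with $h^1(tL)>0$. By Proposition~\ref{prop:delta}(i),
\[\delta_j\ge r+(j-1)(2r-3)\qquad\text{for }1\le j\le t.\]
If $h^1(tL)=1$, take $n=t$. If $h^1(tL)\ge2$, take $n=t+1$, and note that $\delta_{t+1}\ge r+t(2r-3)-1$ by Proposition~\ref{prop:delta}(ii). In both cases
\[g\le1+n(d-r)-(2r-3)\binom n2.\]
This is \eqref{eq:genus} with $a=n-1$. For $a=0$ it reads $i\le1$, and for $a=1$ it reads $m\le1$. Both are excluded by \eqref{eq:mi}.
\end{proof}

\subsection{Positivity}\label{sec:pos}

We now show that the Porteous class is strictly positive in the range allowed by Corollary~\ref{cor:genus}. After a rescaling, the recurrence \eqref{eq:rec} turns this into a statement about convex sequences.

\begin{proposition}\label{prop:pos}
If $r\ge3$, $c\ge 2r-2$, $i\ge r+3$ and \eqref{eq:genus} holds for an integer $a\ge2$, then $N(d,g,r)>0$.
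\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{lem:rec}, so $\sigma=i+r-1$. Every integer $n$ satisfies $(c+\frac32-n)^2\ge\frac14$, that is, $\Gamma\ge2n(c+\frac32)-n^2$. Taking $n=(2r-3)a$ and $n=(2r-4)a$ and using \eqref{eq:genus}, we get
\begin{align}
\Gamma&\ge(4r-6)(i-1),\label{eq:G1}\\
\Gamma&\ge4(r-2)\bigl(i-1+\tfrac12a^2\bigr)\ge4(r-2)(i+1).\label{eq:G2}
\end{align}
Put $v_p=N_p/\binom\sigma p$ for $0\le p\le r$. Then $v_0=0$ and $v_1>0$, and \eqref{eq:rec} becomes
\[v_{p+1}-2v_p+v_{p-1}=\Bigl(\frac{\Gamma}{p(\sigma-p)}-4\Bigr)v_p,\qquad1\le p\le r-1.\]
For $p\le r-2$ we have $p(\sigma-p)\le(r-2)(i+1)$, because $r-2\le\sigma/2$. So the factor in parentheses is nonnegative by \eqref{eq:G2}. By induction, the sequence $v_0,\dots,v_{r-1}$ is convex and strictly increasing. Since $v_0=0$, this gives
\begin{equation}\label{eq:convex}
v_{r-2}\le\frac{r-2}{r-1}\,v_{r-1}.
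\end{equation}
The recurrence for $p=r-1$ now yields
\[v_r=\Bigl(\frac\Gamma{(r-1)i}-2\Bigr)v_{r-1}-v_{r-2}\ge\frac{\Gamma-(3r-4)i}{(r-1)i}\,v_{r-1}.\]
By \eqref{eq:G1} and $i\ge r+3$,
\[\Gamma-(3r-4)i\ge(r-2)i-(4r-6)\ge r(r-3).\]
This proves $v_r>0$ for $r\ge4$. For $r=3$ we have $i\ge6$, so $\Gamma\ge6(i-1)>4(i+1)$. Then \eqref{eq:convex} is strict, and again $v_r>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
If the theorem is false, there is a series $\ell$ as in Section~\ref{sec:setup}. By \eqref{eq:mi}, Corollary~\ref{cor:genus} and Proposition~\ref{prop:pos}, we have $N(d,g,r)>0$. This contradicts Theorem~\ref{thm:cast}.
\end{proof}

\subsection{Gonality}

From here on, $\ell=(L,V)$ is again an arbitrary linear series.

\begin{proposition}\label{prop:gon}
If $C$ carries a sparse $g^r_d$, then $\gon(C)\ge d-2r+3$.
\end{proposition}

\begin{proof}
For $r=2$, the curve is a smooth plane curve of degree $d$, and its gonality is $d-1$. So let $r\ge3$. By Theorem~\ref{thm:degree}, $d\le4r-3$.

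Let $W\subset H^0(A)$ be a base point free pencil of degree $k=\gon(C)$, and suppose that $k\le c+2$. Then $c\ge-1$, so $m\ge0$ by Corollary~\ref{cor:m}. If a nonzero section $t\in H^0(L-A)$ satisfied $tW\subset V$, we would get two independent sections in $V$ vanishing on a divisor of degree $d-k\ge2r-2$. So there is no such section, and $V\otimes W\to H^0(L+A)$ is injective by \eqref{eq:trick}.

The image is a $g^{2r+1}_{d+k}$, whose invariant $i$ equals
\[g-(d+k)+2r+1=g-c-k+1\ge m+2\ge2.\]
By Lemma~\ref{lem:CM}, two independent sections of this series vanish on a divisor of degree $4r-1$. They give a pencil of degree $d+k-4r+1<k$, contradicting the definition of $k$.
\end{proof}

\begin{theorem}[= Theorem~\ref{thm:main}]
Let $\ell$ be a $g^r_d$ on $C$, and let $0\le e\le2r-2$. Then $\ell$ has an $e$-secant $(r-2)$-plane if and only if $\gon(C)\le d-e$.
\end{theorem}

\begin{proof}
If $\deg E=e$ and $\dim V(-E)\ge2$, then $h^0(L-E)\ge2$, so $\gon(C)\le d-e$.

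Conversely, assume that $\gon(C)\le d-e$. If $e\le r-1$, any effective divisor of degree $e$ will do. Otherwise, let $G$ be a sum of $t=2r-2-e$ general points. Then $(L-G,V(-G))$ is a $g^{r-t}_{d-t}$ with $r-t\ge2$, and
\[(d-t)-2(r-t)+2=d-e\ge\gon(C).\]
By Proposition~\ref{prop:gon}, this series is not sparse. So there is an effective divisor $E$ of degree $2(r-t)-2$ with $\dim V(-G-E)\ge2$. The divisor $G+E$ has degree $e$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:irr}]
A general linear section $C=X\cap\PP^{b+1}$ is a smooth connected nondegenerate curve of degree $d$. By Theorem~\ref{thm:degree} with $r=b+1$, there is a $(b-1)$-plane $\Lambda\subset\PP^{b+1}$ such that the finite scheme $Z=\Lambda\cap C=\Lambda\cap X$ has length at least $2b$. This length is less than $d$, since the projection of $C$ from $\Lambda$ is nonconstant. As $Z$ lies on a smooth curve, it is a local complete intersection in $X$. Its Segre class in $X$ therefore has degree equal to its length. By \cite[Proposition 4.4]{Ful98}, the projection of $X$ from $\Lambda$ is dominant of degree $d-\operatorname{length}(Z)$.
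\end{proof}

\begin{remark}
If the Clifford index of $C$ is not computed by a pencil, then any series that computes it is sparse. Applied to these particular series, Theorem~\ref{thm:degree} shows that a curve of Clifford dimension $r\ge3$ has Clifford index at most $2r-3$, which is the value conjectured in \cite{ELMS89}.
\end{remark}

\subsection{Examples}

Two families of curves show that the numerical assumptions in our theorems cannot be weakened.

\begin{claim}
For every $r\ge2$, the conclusion of Theorem~\ref{thm:main} fails for $e=2r-1$.
\end{claim}

\begin{proof}
Take $C=\PP^1$ and $d\ge2r$, so that $\gon(C)=1\le d-e$. The pencils in $H^0(\OO(d))$ with at least $e$ base points form a family of dimension $e+2(d-e-1)=2(d-r)-1$. The $(r+1)$-dimensional subspaces containing a given pencil have codimension $2(d-r)$ in the Grassmannian. So a general $g^r_d$ contains none of these pencils.
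\end{proof}

\begin{claim}
For every $r\ge3$, the conclusion of Theorem~\ref{thm:degree} fails for $d=4r-3$.
\end{claim}

\begin{proof}
Let $S\subset\PP^r$ be a K3 surface of degree $2r-2$ whose Picard group is generated by the hyperplane class $H$ and a line $R$. A smooth curve $C\in|2H+R|$ has degree $4r-3$ and genus $4r-2$. By \cite[Theorem 4.3]{ELMS89} (see also \cite[\S4]{Knu09}), its gonality is $2r$. A $(2r-2)$-secant $(r-2)$-plane would give a pencil of degree at most $2r-1$.
\end{proof}

For $r=3$, the last example is a complete intersection of two cubics. Here $c=3$ and $m=1$, and the series \eqref{eq:gen} is
\[(1-z)(1+6z+6z^2+z^3)=1+5z-5z^3-z^4.\]
The missing coefficient of $z^2$ is Cayley's number of quadrisecant lines.

\begin{thebibliography}{ACGH85}
\bibitem[ACGH85]{ACGH85} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves, Volume I}, Springer, 1985.
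\bibitem[Cas89]{Cas89} G. Castelnuovo, Una applicazione della geometria enumerativa alle curve algebriche, \emph{Rend. Circ. Mat. Palermo} 3 (1889), 27--37.
\bibitem[CM91]{CM91} M. Coppens and G. Martens, Secant spaces and Clifford's theorem, \emph{Compositio Math.} 78 (1991), 193--212.
\bibitem[ELMS89]{ELMS89} D. Eisenbud, H. Lange, G. Martens and F.-O. Schreyer, The Clifford dimension of a projective curve, \emph{Compositio Math.} 72 (1989), 173--204.
\bibitem[Far08]{Far08} G. Farkas, Higher ramification and varieties of secant divisors on the generic curve, \emph{J. Lond. Math. Soc.} 78 (2008), arXiv:0704.0874.
\bibitem[Ful98]{Ful98} W. Fulton, \emph{Intersection Theory}, second edition, Springer, 1998.
\bibitem[Ham96]{Ham96} Y. O. Hamidoune, An isoperimetric method in additive theory, \emph{J. Algebra} 179 (1996), 622--630.
\bibitem[Hui13]{Hui13} J. Huizenga, Restrictions of Steiner bundles and divisors on the Hilbert scheme of points in the plane, \emph{Int. Math. Res. Not.} (2013), arXiv:1102.5580.
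\bibitem[Knu09]{Knu09} A. L. Knutsen, On two conjectures for curves on K3 surfaces, \emph{Internat. J. Math.} 20 (2009), arXiv:0705.0302.
\bibitem[Mac62]{Mac62} I. G. Macdonald, Symmetric products of an algebraic curve, \emph{Topology} 1 (1962), 319--343.
\end{thebibliography}
\end{document}
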